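\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\title[Non-existence of the semiclassical limit]{Non-existence of the semiclassical limit for the focusing nonlinear Schr\"odinger equation with generic smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the semiclassical limit of the focusing cubic Schr\"odinger equation on the line, with a real initial datum independent of the small parameter. The limit is known to exist for short times if the datum is analytic, and for longer times for some special data. We prove that for a dense $G_\delta$ set of Schwartz data, and also for a dense $G_\delta$ set of bell-shaped data, the density has no weak limit at any nonzero time. The main tool is the Hardy decomposition by which Varzugin and Do treated Riemann-Hilbert problems with non-analytic phases. We use it to construct exact analytic interpolants for the norming constants of data extremely close to a given smooth datum.
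\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The standard model for weakly dispersive waves in an unstable medium is the focusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\e u_t+\frac{\e^2}{2}u_{xx}+|u|^2u=0,\qquad u(0,x)=A(x),
\end{equation}
with $\e>0$ small. We take $A$ to be a real Schwartz function and denote the solution by $u^\e[A]$. It is global, remains in the Schwartz class, and depends continuously on $A$ in $L^2$, locally uniformly in $t$ \cite{Caz}. Since it develops oscillations of wavelength $\e$, the natural question is whether the density $|u^\e[A]|^2$ converges in the sense of distributions as $\e\to0$.

For the KdV equation the corresponding question was answered positively, for a large class of data, by Lax and Levermore \cite{LL}. They wrote the solution in terms of a determinant which is a sum of positive terms, and found the largest term. The method was carried over to the defocusing Schr\"odinger equation by Jin, Levermore and McLaughlin \cite{JLM}, and to the odd flows of the focusing hierarchy by Ercolani, Jin, Levermore and MacEvoy \cite{EJLM}. For \eqref{nls} the terms are complex and may cancel. Moreover the formal limit of \eqref{nls} is an elliptic system, whose Cauchy problem is ill posed.

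For analytic data, convergence for short times goes back to G\'erard \cite{Ger}. Kamvissis, McLaughlin and Miller \cite{KMM} went beyond the first breaking time for reflectionless approximations of analytic bell-shaped data; these are exact for $A=\sech x$ and $\e=1/N$. Their first step is to interpolate the norming constants by an analytic function, so that contours can be deformed. Tovbis, Venakides and Zhou \cite{TVZ} treated an explicit family with a rapid phase, and Bertola and Tovbis \cite{BT} described the breaking point.

Much less is known without analyticity. Jenkins and McLaughlin \cite{JM} solved the case of a square barrier up to a second breaking time. Computations of Bronski and Kutz \cite{BK} and of Clarke and Miller \cite{CM} show a strong sensitivity to non-analytic perturbations, while those of Ceniceros and Tian \cite{CT} indicate weak convergence, also for a non-analytic datum. The ill-posedness of elliptic Cauchy problems (see \cite{Met}) does not decide the matter, because a weak limit need not solve the formal limit system. The meaning of the limit for general data is raised in \cite[\S9.7]{KMM}, and the two underlying difficulties are Problems 3 and 7 of Deift's list \cite{Dei}. Recent progress on the direct spectral problem is reviewed in \cite{FHK}. To our knowledge, no smooth datum was known for which the weak limit fails to exist.

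The goal of this paper is to show that failure is generic. We use the idea behind the nonlinear stationary phase method of Do \cite{Do}, which extends work of Varzugin \cite{Var}: an oscillatory function with a monotone phase need not have an analytic continuation, but it is very close to one of its Hardy projections, which has one.

To see why this matters here, let $\sigma\in C_c^\infty$ and $\vartheta'>0$. At negative frequencies, the Fourier transform of $\sigma e^{i\vartheta/\e}$ is smaller than any power of $\e$, but in general not exponentially small. That of its Hardy projection is zero. In \cite{Do} the difference of the two functions is an error term. In \eqref{nls}, exponentially small quantities grow to size one in finite time. Two such functions, used as scattering data, can therefore describe nearly the same initial datum and two different weak limits.

Let $\mathcal S$ be the space of real Schwartz functions. Let $\mathcal B\subset\mathcal S$ be the set of \emph{bell-shaped} functions, those which are positive and have only one critical point $x_*$, with $A''(x_*)<0$. Throughout, $\mathcal X$ is either $\mathcal S$ or $\mathcal B$. Both are Baire spaces.

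\begin{theorem}\label{main}
Let $\mathcal E\subset(0,1]$ be any set accumulating at $0$. There is a dense $G_\delta$ set $\mathcal R\subset\mathcal X$ such that for every $A\in\mathcal R$, as $\e\to0$ in $\mathcal E$:

(i) for every $t\ne0$, the density $|u^\e[A](t,\cdot)|^2$ has no limit in $\mathcal D'(\R)$;

(ii) for every nonempty open interval $T$, $|u^\e[A]|^2$ has no limit in $\mathcal D'(T\times\R)$.
\end{theorem}

This will follow from a statement about individual data. For $\eta>0$ let
\[
\rho(\eta)=\frac1\pi\int_{\{|A|>\eta\}}\frac{\eta\,dy}{\sqrt{A(y)^2-\eta^2}} .
\]
Consider the following conditions on a level $\eta_0>0$ and a time $t_0$:

(A) $\eta_0$ is a regular value of $|A|$, and $\{|A|\ge\eta_0\}$ is a nonempty interval.

(B) $4t_0\eta_0\notin\pi\rho(\eta_0)\mathbb Z$.

\begin{theorem}\label{two}
Let $A\in\mathcal X$.

(i) There are $A^\e\in\mathcal X$ with $A^\e=A+O(\e^\infty)$ in $\mathcal S$ such that $|u^\e[A^\e](t,\cdot)|^2\to A^2$ in $\mathcal D'(\R)$, locally uniformly in $t$.

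(ii) If (A) and (B) hold, there are also $A^\e\in\mathcal X$ with $A^\e=A+O(\e^\infty)$ in $\mathcal S$, a function $\varphi\in C_c^\infty(\R)$, a neighborhood $T$ of $t_0$ and $c>0$, such that for small $\e$
\[
\int\varphi(x)\big(|u^\e[A^\e](t,x)|^2-A(x)^2\big)\,dx\le-c,\qquad t\in T .
\]
\end{theorem}

\noindent\emph{Notes:} 1. In Theorem~\ref{main} the datum does not depend on $\e$. The case $\mathcal X=\mathcal B$ shows that the divergence is not caused by several humps or by zeros of $A$. With $\mathcal E=\{1/N\}$ it gives divergent data arbitrarily close to the example of \cite{KMM}.

2. The heart of the paper is Theorem~\ref{two}(ii), in which $A$ may be nowhere analytic. Part (i) serves as a comparison. It agrees with the physical picture of a non-propagating soliton gas with random phases \cite{Gel,Con}.

3. Theorem~\ref{main} is a statement about category. We make no claim about any prescribed datum, and we do not describe the set of all subsequential limits.

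\subsection{Notational conventions}

1. $O(\e^\infty)$ means $O(\e^M)$ for every $M$, and $X=\e^{O(1)}$ means $\e^C\le|X|\le\e^{-C}$ for some $C$. An estimate in $\mathcal S$ is an estimate in each seminorm. Constants, including those in $\lesssim$ and $\asymp$, never depend on $\e$.

2. A \emph{symbol} is an $\e$-dependent function that is bounded in $C^\infty$ as $\e\to0$. It is \emph{elliptic} if its modulus is also bounded below.

3. $Cf$ is the Cauchy integral of $f$ over $\R$, and $C_\pm f$ are its parts in the upper and lower half planes, or their boundary values. Thus $C_+-C_-=1$, and $\pm C_\pm$ are the Hardy projections.

4. The spectral parameter is $\zeta=\eta+i\xi$, in the half plane $\HH=\{\eta>0\}$. We put
\[
G(\zeta,w)=\log\Big|\frac{\zeta+\bar w}{\zeta-w}\Big|,\qquad G\nu=\int G(\cdot,w)\,d\nu(w),\qquad \|\nu\|^2=\int G\nu\,d\nu .
\]
For real measures of finite energy, $2\pi\|\nu\|^2=\int_\HH|\nabla G\nu|^2$. Hence
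\begin{equation}\label{dual}
2\pi\Big(\int\chi\,d\nu\Big)^2\le\|\nabla\chi\|_2^2\,\|\nu\|^2\qquad\text{for real }\chi\in C_c^\infty(\HH).
\end{equation}

\section{Outline of the proof of Theorem~\ref{main}}

In Section~\ref{hankel} we select finitely many eigenvalues of the Zakharov-Shabat problem and form a determinant $\tau(t,x)$ from them and their norming constants. If these eigenvalues carry almost all of the mass, then $|u|^2$ is weakly close to $\e^2\partial_x^2\log\tau$. The bound is uniform in time and requires nothing of the reflection coefficient.

In Section~\ref{direct} we find enough eigenvalues by WKB analysis. We also show that real relative changes of size $O(\e^\infty)$ in their norming constants change the datum by $O(\e^\infty)$. It then remains to make two choices of these changes.

Section~\ref{hardy} prepares the important choice. From two Hardy projections, one for each half plane, we build a function that is analytic near $\eta_0$, has controlled growth, and almost interpolates the norming constants. One more Hardy projection makes its values at the eigenvalues real. We then \emph{declare} these values to be the new norming constants.

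In Section~\ref{size} we compute the largest term in the expansion of $\tau$. It does not depend on $t$ and corresponds to the density $A^2$. In Section~\ref{first} we choose the changes so that there is essentially no cancellation, which gives Theorem~\ref{two}(i). In Section~\ref{second} we use the interpolant to replace the eigenvalues near $\eta_0$ by a contour around them. This lowers $\tau$ by a factor $e^{-c/\e^2}$ and gives Theorem~\ref{two}(ii). Finally, in Section~\ref{baire}, a category argument shows that a generic datum imitates each of the two families along a subsequence.

\section{Hankel operator formulation for the density}\label{hankel}

We recall the standard scattering theory \cite{ZS,FT}. With $\sigma_3=\operatorname{diag}(1,-1)$ and $Q=\left(\begin{smallmatrix}0&u\\-\bar u&0\end{smallmatrix}\right)$, equation \eqref{nls} is the compatibility condition for
\begin{equation}\label{zs}
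\e\psi_x=(\zeta\sigma_3+Q)\psi
\end{equation}
and $\e\psi_t=(i\zeta^2\sigma_3+i\zeta Q+\frac i2\sigma_3(\e Q_x-Q^2))\psi$. Let $\theta(\zeta)=x\zeta+it\zeta^2$. The Jost solutions $\psi^\pm=m^\pm e^{\mp\theta/\e}$ solve both equations and are analytic in $\HH$. They are normalized by $m^-\to(1,0)^T$ as $x\to-\infty$ and $m^+\to(0,1)^T$ as $x\to+\infty$. Since $\e\partial_x|m^-|^2=-4\eta|m_2^-|^2$ and $\e\partial_x|m^+|^2=4\eta|m_1^+|^2$, we have $|m^\pm|\le1$.

The function $a(\zeta)=\det(\psi^-,\psi^+)$ is independent of $(t,x)$. At a zero $\eta_j$ of $a$ we have $\psi^-=b_j\psi^+$, and the \emph{norming constant} $b_j$ is also independent of $(t,x)$.

Let $\eta_1,\dots,\eta_n$ be distinct positive simple zeros of $a$, not necessarily all the zeros. Define
\[
B(\zeta)=\prod_{j=1}^n\frac{\zeta-\eta_j}{\zeta+\eta_j},\qquad c_j=\frac{b_je^{-2\theta(\eta_j)/\e}}{B'(\eta_j)},\qquad\tau(t,x)=\det(1+H^*H),
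\]
where $H$ is the Hankel operator on $L^2(0,\infty)$ with kernel $\sum_jc_je^{-\eta_j(s+s')}$.

\begin{lemma}\label{detlemma}
For every $t$ and every $\varphi\in C_c^\infty(\R)$,
\begin{align*}
\Big|\int\varphi|u|^2dx-\e^2\int\varphi''\log\tau\,dx\Big|
&\le\|\varphi\|_\infty\Big(\|u\|_2^2-4\e\sum_j\eta_j\Big)\\
&\quad+\e^2\|\varphi''\|_1\Big(n\log2+2\sum_j\log\Big|\frac{B'(\eta_j)}{a'(\eta_j)}\Big|\Big).
\end{align*}
\end{lemma}

\proof
Fix $t$. We use the classical Darboux transformation \cite{MS}. Let $\phi\ne0$ solve \eqref{zs} for a potential $v$ at $\zeta=\eta>0$, and let $P=\phi\phi^*/|\phi|^2$. Then $D(\zeta)=1-\frac{2\eta}{\zeta+\eta}P$ maps solutions for $v$ to solutions for $\tilde v=v+4\eta P_{12}$, and
\begin{equation}\label{darboux}
|\tilde v|^2=|v|^2+\e^2\partial_x^2\log|\phi|^2 .
\end{equation}
We call $\phi$ the seed.

Apply this to $u$, with the eigenfunction at $\eta_1$ as the seed. We get a Schwartz potential $v$ of mass $\|u\|_2^2-4\e\eta_1$, with Jost solutions $\psi_v^\pm=\frac{\zeta+\eta_1}{\zeta-\eta_1}D\psi^\pm$. Thus the factor $\frac{\zeta-\eta_1}{\zeta+\eta_1}$ is removed from $a$, and the other $b_j$ are unchanged. The inverse relation is
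\[
\psi^\pm=\Big(1-\frac{2\eta_1}{\zeta+\eta_1}(1-P)\Big)\psi_v^\pm .
\]
At $\zeta=\eta_1$ it shows that $1-P$ is the projection on $\psi_v^--b_1\psi_v^+$. So $u$ is the transform of $v$ with this seed.

After $n$ such steps we reach a potential, again called $v$, with $a_v=a/B$ and mass $\|u\|_2^2-4\e\sum\eta_j$. We recover $u$ from $v$ by successive transformations, starting from the seeds $\phi_j=\psi_v^-(\eta_j)-b_j\psi_v^+(\eta_j)$. Write $\Gamma(\phi)$ for the matrix with entries $\phi_j^*\phi_k/(\eta_j+\eta_k)$. Each transformation replaces this matrix by the Schur complement of the diagonal entry of the seed just used. So \eqref{darboux} gives
\[
|u|^2=|v|^2+\e^2\partial_x^2\log\det\Gamma(\phi).
\]

Now $\phi_j=e^{\theta(\eta_j)/\e}M(\eta_j)w_j$, where $M=(m_v^-,m_v^+)$ and $w_j=(1,-b_je^{-2\theta(\eta_j)/\e})^T$. The exponential factors add an affine function of $x$ to $\log\det\Gamma$. Both $M$ and its adjugate are analytic in $\HH$ with norm at most $\sqrt2$, and their product is $a_v$. Positivity of their Pick matrices gives $\Gamma(Mw)\le2\Gamma(w)$ and $\Gamma(a_vw)\le2\Gamma(Mw)$. Therefore
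\[
2^{-n}\prod_j|a_v(\eta_j)|^2\le\frac{\det\Gamma(Mw)}{\det\Gamma(w)}\le2^n,\qquad |a_v(\eta_j)|=\Big|\frac{a'(\eta_j)}{B'(\eta_j)}\Big|\le1 .
\]
Finally, let $\mathsf C=(1/(\eta_j+\eta_k))$, $\mathsf d=\operatorname{diag}(1/B'(\eta_j))$ and $\mathsf c=\operatorname{diag}(c_j)$. Cauchy's formula $\mathsf C^{-1}=\mathsf d\mathsf C\mathsf d$ yields $\det\Gamma(w)=\det\mathsf C\,\det(1+\mathsf C\bar{\mathsf c}\mathsf C\mathsf c)=\tau\det\mathsf C$.
\endproof

We shall use the following expansion. Let $e_\zeta(s)=e^{-\zeta s}$, and suppose that the kernel of $H$ is written as $\int e_\zeta\otimes e_\zeta\,d\mathfrak m(\zeta)$ for some complex measure $\mathfrak m$ with compact support in $\HH$. For $Z=(\zeta_1,\dots,\zeta_q)$ put $e_Z=e_{\zeta_1}\wedge\dots\wedge e_{\zeta_q}$. Then
\begin{equation}\label{wedge}
\tau=\sum_{q=0}^n\|\wedge^qH\|_{HS}^2,\qquad\wedge^qH=\frac1{q!}\int e_Z\otimes e_Z\,d\mathfrak m^{\otimes q}(Z),
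\end{equation}
and by Cauchy's determinant
\begin{equation}\label{cauchy}
\|e_Z\otimes e_Z\|_{HS}=\prod_i(2\Re\zeta_i)^{-1}\exp\Big(-\sum_{i\ne l}G(\zeta_i,\zeta_l)\Big).
\end{equation}

\section{Scattering data of real potentials}\label{direct}

Fix $A\in\mathcal X$. We assume $A\ne0$, since Theorem~\ref{two} is trivial otherwise. Define
\[
d\mu_y(\eta)=\frac{\eta\,1_{\{0<\eta<|A(y)|\}}\,d\eta}{\pi\sqrt{A(y)^2-\eta^2}},\qquad\lambda_x=\int_x^\infty\mu_y\,dy,\qquad\mu=\int_\R\mu_y\,dy=\rho\,d\eta,
\]
and $\gamma(y,\zeta)=|\Re\sqrt{\zeta^2-A(y)^2}|$. The measure $\mu$ is finite, and
\begin{equation}\label{weyl}
G\mu_y(\zeta)=\Re\zeta-\gamma(y,\zeta)\in[0,|A(y)|],\qquad\int\eta\,d\mu_y=\frac{A(y)^2}4 .
\end{equation}
The first identity holds because both sides have the same Laplacian and vanish on $\partial\HH$ and at infinity. In particular $G\mu$ is continuous, and $G\lambda_x(\zeta)$ is jointly continuous. Put
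\[
g^+(y,\eta)=-\eta y-G\lambda_y(\eta),\qquad g^-(y,\eta)=-g^+(y,\eta)-G\mu(\eta),
\]
so that $\partial_yg^\pm=\mp\gamma$.

The regular values of $|A|$ in $(0,\max|A|)$ form an open set, of full measure by Sard's theorem. Exhaust it by an increasing sequence $K_1,K_2,\dots$ of finite unions of compact intervals. If (A) is assumed, let $\eta_0$ be interior to $K_1$. We fix an integer $p\ge1$ and write $K=K_p$. Constants may depend on $p$ unless we say otherwise.

Let $J$ be a component of $K$. For $\eta\in J$ the set $\{|A|\ge\eta\}$ consists of a fixed number of intervals $W_1<\dots<W_m$, the \emph{wells}. Choose points
\[
-\infty=x_0<y_1<x_1<\dots<y_m<x_m=+\infty
\]
such that, for all $\eta\in J$, the point $y_k$ is interior to $W_k$ and no $x_k$ lies in a well. Let
\[
\Phi_k(\eta)=\int_{W_k}\sqrt{A^2-\eta^2}\,dy,\qquad\rho_k=-\Phi_k'/\pi .
\]
These functions, and $g^\pm(y_k,\cdot)$, are smooth on $J$. Also $\rho_k>0$ and $\sum_k\rho_k=\rho$.

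\subsection{Eigenvalues and norming constants}

\begin{proposition}\label{wkb}
For small $\e$ there is a real potential $A_p^\e=A+O(\e^p)$ in $\mathcal S$, equal to $A+\e^p\sech(x-x_*)$ if $A\in\mathcal B$, whose function $a$ has simple zeros $\eta_1,\dots,\eta_n\in K$ with the following properties. Each $\eta_j$ is attached to a well, whose point $y_k$ we denote by $y(j)$.

(i) The zeros attached to $W_k$ have consecutive spacings $(1+o(1))\e/\rho_k(\eta_j)$ and reach to within $O(\e)$ of the ends of $J$. Any two of the $\eta_j$ are at least $\e^C$ apart.

(ii) The $b_j$ are real, and uniformly in $j$
\[
\e\log|b_j|=(g^--g^+)(y(j),\eta_j)+o(1),\qquad\e\log|a'(\eta_j)|=-G\mu(\eta_j)+o(1).
\]

(iii) The real eigenfunction $\phi=(\phi_1,\phi_2)^T$ at $\eta_j$ with $\|\phi\|_2=1$ satisfies $|\int\phi_1\phi_2|\gtrsim1$, and $|\partial_x^l\phi|\lesssim\e^{-C_l}e^{-|x|}$ for each $l$.

(iv) Suppose that $J$ has only one well, and let $f=(g^--g^+)(y_1,\cdot)$. For every odd integer $\kappa$ there is an elliptic symbol $\sigma$ on $J$ with
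\[
b_j=\sigma(\eta_j)\,e^{(f-i\kappa\Phi_1)(\eta_j)/\e}\,(1+O(\e^\infty)),\qquad\eta_j\in J .
\]
\end{proposition}

\proof
We work at $t=0$, with $\eta$ in a slight enlargement of $J$.

\smallskip\noindent\underline{\it Step 1: one well.}
Suppose $A>0$ on $W_k$; the other sign is reduced to this one by conjugating with $\sigma_3$. Then $\eta+A>0$ on $(x_{k-1},x_k)$. With $w=\psi_1-\psi_2$ and $dX=(\eta+A)dx$, the system \eqref{zs} becomes
\[
\e^2\frac{d^2w}{dX^2}=\frac{\eta-A}{\eta+A}\,w,\qquad\psi_1+\psi_2=\e\frac{dw}{dX}.
\]
This equation has two simple turning points. The Liouville-Green and Airy approximations \cite[Ch.~10, Thm.~3.1 and Ch.~11, Thm.~7.1]{Olv} hold to all orders for smooth coefficients, and give the following two facts. Let $d_k(x)=|\int_{y_k}^x\gamma\,dy|$.

(W1) There are real solutions $L_k,\tilde L_k$ with $|\det(L_k,\tilde L_k)|\asymp1$ and
\[
|L_k|\le\e^{-C}e^{-d_k/\e},\qquad|\tilde L_k|\le\e^{-C}e^{d_k/\e}\qquad\text{on }(x_{k-1},y_k].
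\]
At the finite endpoints of this interval, $|L_k|\asymp e^{-d_k/\e}$ and $|\tilde L_k|\asymp e^{d_k/\e}$. If $x_{k-1}$ is finite, their directions there tend respectively to the expanding and the contracting eigenvector of $\eta\sigma_3+Q$. There is a similar pair $R_k,\tilde R_k$ on $[y_k,x_k)$, with the two eigenvectors exchanged. We may take $L_1=e^{-g^-(y_1)/\e}\psi^-$ and $R_m=e^{-g^+(y_m)/\e}\psi^+$.

(W2) Let $\Phi_k^-$ and $\Phi_k^+$ be the parts of the integral $\Phi_k$ to the left and right of $y_k$. There are elliptic scalar symbols $\sigma^\pm$, and a vector symbol $\mathbf e$ with $|\det(\Re\mathbf e,\Im\mathbf e)|\asymp1$, such that up to $O(\e^\infty)$
\[
L_k(y_k)=\Re\big(\sigma^-e^{i\Phi_k^-/\e}\mathbf e\big),\qquad R_k(y_k)=\Re\big(\sigma^+e^{-i\Phi_k^+/\e}\mathbf e\big).
\]

Here $\mathbf e$ is the value at $y_k$ of the complex WKB solution in the well. The symbols are asymptotic sums of coefficients given by explicit recursions. They are therefore symbols jointly in $\eta$ and $s$ if $A$ is replaced by a finite sum $A+\sum s_\alpha\chi_\alpha$, with $\chi_\alpha\in\mathcal S$ and $s$ small, and the errors are uniform. By (W2),
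\begin{equation}\label{bs}
\det(L_k,R_k)=\alpha_k\sin\Theta_k+O(\e^\infty),\qquad\Theta_k=\frac{\Phi_k}\e+\arg\frac{\sigma^-}{\sigma^+},
\end{equation}
with a real elliptic symbol $\alpha_k$. We call the solutions of $\Theta_k(\eta)\in\pi\mathbb Z$ the \emph{roots} of $W_k$. They have the spacing stated in (i).

\smallskip\noindent\underline{\it Step 2: separation of the roots.}
If $A\in\mathcal B$, there is only one well, and we take $A_p^\e$ as stated. Otherwise, for each pair $\alpha=(J,k)$ let $\chi_\alpha\ge0$ be a nonzero bump supported in the interior of $W_k$ for all $\eta\in J$. Then $|\partial_{s_\alpha}\Phi_k|\asymp1$, and $\partial_{s_\alpha}\Phi_l=0$ for the other wells over $J$. So the difference between a root of $W_k$ and a root of $W_l$ is monotone in $s_\alpha$, with derivative of size $\asymp1$.

There are $O(\e^{-2})$ pairs of roots. Hence the $s$ in the cube $0\le s_\alpha\le\e^p$ for which two roots are within $\e^{p+3}$ fill a fraction $O(\e)$ of the cube. Choose any other $s$ in the cube and put $A_p^\e=A+\sum s_\alpha\chi_\alpha$. In both cases $\Phi_k$ and $g^\pm(y_k,\cdot)$ change by $O(\e^p)$ in $C^\infty$, which we absorb in the symbols.

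\smallskip\noindent\underline{\it Step 3: matching.}
Let $\eta$ be within $\e^{p+4}$ of a root of $W_k$. Then $\det(L_l,R_l)=\e^{O(1)}$ for $l\ne k$. We claim that for $l\le k$
\begin{equation}\label{match}
\psi^-(y_l)=N_l\big(L_l(y_l)+O(\e^\infty)\big),\qquad N_l=\e^{O(1)}e^{g^-(y_l)/\e},
\end{equation}
and $|\psi^-|\le\e^{-C}e^{g^-/\e}$ on $(-\infty,y_l]$. For $l=1$ this is (W1). Assume it for some $l<k$. In the basis $R_l,\tilde R_l$ the coefficients of $\psi^-$ are $O(|N_l|)$ and $\e^{O(1)}N_l$. So $\psi^-(x_l)$ has size $\e^{O(1)}e^{g^-(x_l)/\e}$, and its direction tends to the expanding eigenvector. Now expand it in the basis $L_{l+1},\tilde L_{l+1}$. The first coefficient $N_{l+1}$ has the stated size, and the second is $O(|N_{l+1}|e^{-2d_{l+1}(x_l)/\e})$. With (W1), this proves the claim for $l+1$.

The same argument applies to $\psi^+$ from the right, with a factor $N_k'=\e^{O(1)}e^{g^+(y_k)/\e}$. The real numbers $N_k,N_k'$ keep their signs as $\eta$ varies, because $\psi^\pm(y_k)$ and the main terms in (W2) are continuous and nonzero. By \eqref{bs},
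\[
a=N_kN_k'\big(\alpha_k\sin\Theta_k+O(\e^\infty)\big).
\]
So $a$ changes sign within $O(\e^\infty)$ of each root. Choose one zero there, and keep it if it lies in $K$. This gives (i) and the formula for $|b_j|$. If there is one well, (W2) gives
\[
b_j=e^{f/\e}\,|\sigma^-/\sigma^+|\,e^{i\Theta_1}(1+O(\e^\infty)),\qquad e^{i\Theta_1}=\pm1+O(\e^\infty),
\]
at $\eta_j$. We may replace $e^{i\Theta_1}$ by $e^{-i\kappa\Theta_1}$, which proves (iv).

\smallskip\noindent\underline{\it Step 4: the eigenfunctions.}
By \eqref{zs}, $\|\phi\|_2^2\gtrsim\e|\phi(y_k)|^2$. So Step 3 gives $|\phi|\le\e^{-C}e^{-d_k/\e}$ on $\R$. Together with \eqref{zs}, this gives the pointwise bounds in (iii). It also shows that $\phi$ is exponentially small outside any fixed neighborhood of $W_k$.

Integrating $\e(|\phi|^2)'=2\eta(\phi_1^2-\phi_2^2)$, we find $\int\phi_1^2=1/2$. Near $W_k$ the potential has a fixed sign and is bounded away from zero, and
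\[
\phi_1\phi_2=\frac{1}{A_p^\e}\Big(\frac\e2(\phi_1^2)'-\eta\phi_1^2\Big).
\]
Integrate against a cutoff equal to $1$ near $W_k$. The first term contributes $O(\e)$, so $|\int\phi_1\phi_2|\gtrsim1$. Finally, the standard identity $\e a'(\eta_j)=\int(\psi_1^-\psi_2^++\psi_2^-\psi_1^+)dx$ gives
\[
a'(\eta_j)=\e^{O(1)}N_kN_k'=\e^{O(1)}e^{-G\mu(\eta_j)/\e}.
\]
Thus the zeros are simple and (ii) holds.
\endproof

\subsection{Perturbation of the norming constants}

The next lemma adapts the classical Gelfand-Levitan formula for isospectral deformations; see \cite{PT} for Sturm-Liouville operators.

\begin{lemma}\label{gl}
Let $\tilde b_j$ be real numbers with $\max_j|\tilde b_j/b_j-1|=O(\e^\infty)$. For small $\e$ there is $\tilde A\in\mathcal X$, with $\tilde A=A_p^\e+O(\e^\infty)$ in $\mathcal S$, which has the same function $a$ as $A_p^\e$ and has norming constants $\tilde b_j$ at $\eta_j$.
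\end{lemma}

\proof
Let $\mathsf J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, so that $Q=A_p^\e\mathsf J$ and $\mathsf J\sigma_3\mathsf J=\sigma_3$. Let $\phi^j$ be the normalized real eigenfunction at $\eta_j$. Let $X_j$ be the real multiple of the row $(\phi^j)^T\mathsf J$ for which
\[
\e^{-1}\int X_j\sigma_3\phi^j\,dx=b_j/\tilde b_j-1 .
\]
By Proposition~\ref{wkb}(iii), the multiplier is $O(\e^\infty)$. Let $Y$ be the $2\times2n$ matrix with columns $\phi^j$ followed by $\mathsf J\phi^j$, and $X$ the $2n\times2$ matrix with rows $X_j$ followed by $X_j\mathsf J$. With $Z=\operatorname{diag}(\eta_1,\dots,\eta_n,-\eta_1,\dots,-\eta_n)$,
\[
\e Y'=\sigma_3YZ+QY,\qquad\e X'=-ZX\sigma_3-XQ .
\]
Put $\Omega=1+\e^{-1}\int_{-\infty}^xX\sigma_3Y=1+O(\e^\infty)$ and $P=Y\Omega^{-1}X$. Differentiation shows that $XY=\Omega Z-Z\Omega$. In particular $\Omega(+\infty)$ is diagonal, with $j$th entry $b_j/\tilde b_j$.

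If $\psi$ solves \eqref{zs}, then $\omega=(\zeta-Z)^{-1}X\psi$ satisfies $\e\omega'=X\sigma_3\psi$. Let $\tilde\psi=\psi-Y\Omega^{-1}\omega$. The identities above give $YZ\Omega^{-1}\omega=\zeta Y\Omega^{-1}\omega-P\tilde\psi$, and hence
\[
\e\tilde\psi'=\big(\zeta\sigma_3+Q+[\sigma_3,P]\big)\tilde\psi .
\]
For the block matrix $N=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ we have $\mathsf JY=YN$ and $X\mathsf J=N^{-1}X$. So $\Omega$ commutes with $N$, and $\mathsf JP\mathsf J=P$. It follows that $[\sigma_3,P]=2P_{12}\mathsf J$, and the new potential is the real function $\tilde A=A_p^\e+2P_{12}$.

Since $X$ and $Y$ decay, Jost solutions are mapped to Jost solutions and $a$ is unchanged. For $\psi^\pm$ we have $\e\omega=\int_{\pm\infty}^xX\sigma_3\psi^\pm$, which remains meaningful at $\zeta=\eta_j$. There $\psi^-=b_j\psi^+=\alpha\phi^j$ for some $\alpha$. Writing $\mathbf e_j$ for the $j$th unit vector, we get
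\[
\tilde\psi^-=\alpha Y\Omega^{-1}\mathbf e_j,\qquad\tilde\psi^+=\alpha b_j^{-1}Y\Omega^{-1}\Omega(+\infty)\mathbf e_j=\tilde b_j^{-1}\tilde\psi^- .
\]

Finally, $P$ and each of its derivatives are $O(\e^\infty)e^{-|x|}$. This gives the estimate in $\mathcal S$. If $A\in\mathcal B$, then $(A_p^\e)''\le-c<0$ near $x_*$, and $|(A_p^\e)'|\gtrsim\e^pe^{-|x|}$ elsewhere. So $\tilde A\in\mathcal B$.
\endproof

\section{Hardy decomposition and analytic interpolation}\label{hardy}

We begin with the smooth case of the localization principle of Varzugin and Do \cite[Lemma~5.1]{Do}.

\begin{lemma}\label{do}
Let $\sigma$ be a symbol with fixed compact support, and let $\vartheta$ be real and smooth, with $\pm\vartheta'>0$ on that support. Then $C_\mp(\sigma e^{i\vartheta/\e})=O(\e^\infty)$ in every Sobolev space.
\end{lemma}

\proof
Take the upper sign. For $k\ge0$, the phase in $\int\sigma e^{i(\vartheta/\e+k\eta)}d\eta$ has derivative $\gtrsim k+1/\e$, and its higher derivatives are $O(1/\e)$. After $M$ integrations by parts the integral is $O((k+1/\e)^{-M})$. Now use Plancherel's theorem.
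\endproof

We need a version in which the phase is complex and the approximation is analytic on both sides of the axis. Let $\mathcal Q_r$ be the square $|\eta-\eta_0|<r$, $|\xi|<r$.

\begin{lemma}\label{subst}
Let $S$ be a smooth complex function on a neighborhood of $\eta_0$ in $\R$, and let $\delta>0$. There is $r>0$ such that, for every symbol $\sigma$ on this neighborhood, there are analytic functions $\beta_0$ on $\mathcal Q_r$ with
\begin{gather*}
\beta_0(\eta)=e^{S(\eta)/\e}\big(\sigma(\eta)+O(\e^\infty)\big),\\
\e\log|\beta_0(\eta+i\xi)|\le\Re S(\eta)-\xi\Im S'(\eta_0)+\delta|\xi|+o(1),
\end{gather*}
uniformly on $\mathcal Q_r$.
\end{lemma}

\proof
Translate $\eta_0$ to $0$. After factoring out the exponential of an affine function, we may assume $S(0)=S'(0)=0$. Let $\chi\in C_c^\infty(-3,3)$ equal $1$ on $[-2,2]$, put $\chi_r=\chi(\cdot/r)$ with $r<1/6$, and replace $S,\sigma$ by $\chi_rS,\chi_r\sigma$. By scaling, $S'$ and $C_\pm(\Re S')$ are $O(r)$ in $L^\infty$.

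\smallskip\noindent\underline{\it Step 1: one half plane at a time.}
For $\pm\xi\ge0$ define
\[
P_\pm=\pm2C_\pm(\Re S)\mp\tfrac i2\delta\zeta,\qquad v=\Re P_\pm .
\]
The function $v$ is continuous on $\mathbb C$ and equals $\Re S$ on $\R$. For small $r$ it satisfies $v\le\Re S(\eta)+\delta|\xi|$. On $\R$ we have $S-P_\pm=i\vartheta_\pm$, where $\vartheta_\pm$ is real and $\vartheta_\pm'=\pm\delta/2+O(r)$. For small $r$ these phases have the monotonicity required in Lemma~\ref{do}. Hence the functions
\[
\beta_\pm=\pm e^{P_\pm/\e}\,C_\pm\big(\sigma e^{i\vartheta_\pm/\e}\big),
\]
which are analytic for $\pm\xi>0$, have boundary values $e^{S/\e}(\sigma+O(\e^\infty))$, with the error measured in $C^1$. By the maximum principle, $|\beta_\pm|\lesssim e^{v/\e}$.

\smallskip\noindent\underline{\it Step 2: an analytic weight.}
We discretize a logarithmic potential, as is usual in weighted approximation \cite{Tot}. The measure $\Delta v/2\pi$ is carried by $\R$ and has density $q=\delta/2\pi+O(r)>0$. So in the unit disc
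\[
v=U+\Re h_0,\qquad U(\zeta)=\int_{-1}^1\log|\zeta-y|\,q(y)\,dy,
\]
with $h_0$ analytic. Let $z_1<z_2<\dots$ be all the points of $[-1,1]$ with $\int_{-1}^{z_l}q=l\e$, and put
\[
E(\zeta)=e^{h_0(\zeta)/\e}\prod_l(\zeta-z_l-i\e).
\]
We have $|\zeta-y-i\e|\le|\zeta'-y|$ for $\zeta'=\eta+i(|\xi|+\e)$, with equality if $\xi=0$. The function $y\mapsto\log|\zeta'-y|$ has size and total variation $O(\log\frac1\e)$ on $[-1,1]$. Its sum over the $z_l$ is therefore $U(\zeta')/\e+O(\log\frac1\e)$. Also $U(\zeta')=U(\zeta)+O(\e)$, since $U$ is even in $\xi$ and $\partial_\xi U$ is bounded. Thus
\[
|E|\le\e^{-C}e^{v/\e}\ \text{ in the disc},\qquad E=\e^{O(1)}e^{\Re S/\e}\ \text{ on its real diameter}.
\]

\smallskip\noindent\underline{\it Step 3: gluing.}
On $[-3r,3r]$ we have $E'/E=O(\e^{-2})$. Hence $k=\chi_r(\beta_+-\beta_-)/E$ is $O(\e^\infty)$ in $C^1$, and $Ck=O(\e^\infty)$ uniformly on $\mathbb C$. Define $\beta_0=\beta_\pm-E\,C_\pm k$ for $\pm\xi>0$. It has no jump across $(-2r,2r)$, so it is analytic on $\mathcal Q_r$. It differs from $\beta_\pm$ by $O(\e^\infty)e^{v/\e}$, and both assertions follow.
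\endproof

The values $\beta_0(\eta_j)$ need not be real, as Lemma~\ref{gl} requires. A full interpolation of the error would add too much growth. However, only imaginary parts have to be corrected, and for this half of the frequencies suffice.

\begin{proposition}\label{interp}
Assume (A). Let $\rho_0=\rho(\eta_0)$, let $f$ be as in Proposition~\ref{wkb}(iv), and let $k\in\mathbb Z$ and $\delta>0$. There are $r>0$, independent of $p$, and analytic functions $\beta$ on $\mathcal Q_r$ such that:

(i) for $\eta_j\in\mathcal Q_r$, the value $\beta(\eta_j)$ is real and equals $b_j(1+O(\e^\infty))$;

(ii) $\e\log|\beta(\eta+i\xi)|\le f(\eta)-\pi\rho_0\min\big(k\xi,(k+1)\xi\big)+2\delta|\xi|+o(1)$ on $\mathcal Q_r$.
\end{proposition}

\proof
Let $\kappa$ be the odd one of $k,k+1$. Below, the upper sign is used if $\kappa=k$ and the lower sign otherwise. Apply Lemma~\ref{subst} to $S=f-i\kappa\Phi_1$ and the symbol of Proposition~\ref{wkb}(iv). Here $\Im S'(\eta_0)=\kappa\pi\rho_0$, and $\beta_0(\eta_j)=b_j(1+\upsilon_j)$ with complex $\upsilon_j=O(\e^\infty)$.

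Let $\Lambda=(\pi\rho_0+\delta)/\e$. If $r$ is small, the $\eta_j$ in $\mathcal Q_r$ are separated by at least $(1+c)\pi/\Lambda$, for some fixed $c>0$. Ingham's inequality \cite{Ing} states that then
\[
\sum|\alpha_j|^2\lesssim\Lambda^{-1}\int_{-\Lambda}^\Lambda\Big|\sum\alpha_je^{i\eta_js}\Big|^2ds .
\]
By duality, for all data $(g_j)$ there is a function $g(\eta)=\int_{-\Lambda}^\Lambda\hat g(s)e^{is\eta}ds$, linear in the data, with $g(\eta_j)=g_j$ and $\|\hat g\|_1\lesssim\|(g_j)\|_{\ell^2}$. For real data we replace $g$ by its real part. The entire function $h=\pm2iC_\pm g$ then satisfies
\[
\Im h(\eta_j)=g_j,\qquad|h(\eta+i\xi)|\lesssim\|(g_j)\|_{\ell^2}\max(1,e^{\mp\Lambda\xi}).
\]
Put $\beta=\beta_0(1+h)$. The values $\beta(\eta_j)$ are real exactly when
\[
g_j+\Im\big(\upsilon_jh(\eta_j)\big)=-\Im\upsilon_j .
\]
This is a real linear system for $(g_j)$ whose matrix is $1+O(\e^\infty)$. Its solution is $O(\e^\infty)$, which gives (i). Multiplying the bounds for $\beta_0$ and $1+h$ gives (ii).
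\endproof

\section{Size of the determinant}\label{size}

In this section $\tilde b_j$ are any numbers as in Lemma~\ref{gl}, $u=u^\e[\tilde A]$, and $c_j,H,\tau$ are formed from $(\eta_j,\tilde b_j)$. Note that $n\e\le\mu(\R_+)+o(1)$. We write $o_*(1)$ for a quantity $X$ with $\lim_{p\to\infty}\limsup_{\e\to0}|X|=0$. Estimates are uniform in $t$ and locally uniform in $x$. Let $\mu_K=\mu|_K$ and
\[
F(x)=\frac12\int_x^\infty(y-x)A(y)^2dy,\qquad F^-(x)=\frac12\int_{-\infty}^x(x-y)A(y)^2dy .
\]

The functions $G\mu_K$ and $G(\mu-\mu_K)$ are lower semicontinuous and have a continuous sum, so they are continuous. They vanish on $\partial\HH$ and at infinity. By Dini's theorem, $G(\mu-\mu_K)\to0$ uniformly as $p\to\infty$.

By Proposition~\ref{wkb}(i), the $\eta_l$ with $0<|\eta_l-\eta_j|<r$ contribute $O(r\log\frac1r+\e\log\frac1\e)$ to $\e\sum_lG(\eta_j,\eta_l)$. So Riemann sums of $G$ over the $\eta_j$, or over subsets of them, converge despite the singularity. In particular,
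\begin{equation}\label{blaschke}
\e\log|B'(\eta_j)|=-G\mu_K(\eta_j)+o(1),\qquad\e\log|B(\zeta)|=-G\mu_K(\zeta)+o(1).
\end{equation}
The second formula holds on compact subsets of $\HH$, at distance $\gtrsim\e$ from the $\eta_j$. Now Lemma~\ref{detlemma}, Proposition~\ref{wkb}(ii) and \eqref{weyl} give
\begin{equation}\label{density}
\int\varphi\,(|u|^2-A^2)\,dx=\int\varphi''\,(\e^2\log\tau-2F)\,dx+o_*(1).
\end{equation}

The next computation is that of Lax and Levermore \cite{LL,EJLM}. Let $\ell_x(y,\eta)=\int_x^y\gamma(y',\eta)dy'$. As a function of $y$ it is constant on each well, nonnegative for $y>x$ and nonpositive for $y<x$. Put $\ell_j=\ell_x(y(j),\eta_j)$. The definition of $g^\pm$ gives
\begin{equation}\label{identity}
(g^--g^+)(y,\eta)-2x\eta+G\mu(\eta)=2G\lambda_x(\eta)+2\ell_x(y,\eta),
\end{equation}
and therefore
\begin{equation}\label{cj}
\e\log|c_j|=2G\lambda_x(\eta_j)+2\ell_j-G(\mu-\mu_K)(\eta_j)+o(1).
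\end{equation}
We also have
\begin{equation}\label{F}
\begin{split}
F(x)&=\|\lambda_x\|^2+2\int_x^\infty\!\!\int\ell_x\,d\mu_y\,dy,\\
F^-(x)&=\|\mu-\lambda_x\|^2-2\int_{-\infty}^x\!\int\ell_x\,d\mu_y\,dy .
\end{split}
\end{equation}
Indeed, the first right-hand side vanishes at $+\infty$, and by \eqref{weyl} its derivative is
\[
-2\int\big(G\mu_x+\gamma(x,\cdot)\big)d\lambda_x=-2\int\eta\,d\lambda_x=F'(x).
\]
The second formula follows by reflection.

For $I\subset\{1,\dots,n\}$ let $e_I=\bigwedge_{j\in I}e_{\eta_j}$ and $w_I=\prod_{j\in I}|c_j|\cdot\|e_I\otimes e_I\|_{HS}$. These numbers do not depend on $t$.

\begin{lemma}[Lower bounds]\label{lower}
We have
\[
\e^2\log\max_Iw_I\ge F+o_*(1),\qquad\e^2\log\tau\ge2\max(0,F-F^-)+o_*(1).
\]
\end{lemma}

\proof
The functions $\e^2\log w_I$ are uniformly Lipschitz in $x$, so we may fix $x$. If $\e\sum_{j\in I}\delta_{\eta_j}\to\nu$, then \eqref{cauchy} and \eqref{cj} give
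\[
\e^2\log w_I=\|\lambda_x\|^2-\|\lambda_x-\nu\|^2+2\e\sum_{j\in I}\ell_j+o_*(1).
\]
Choose $I$ so that its points attached to $W_k$ have limiting density
\[
\frac1\pi\int_{W_k\cap(x,\infty)}\frac{\eta\,dy}{\sqrt{A^2-\eta^2}}\le\rho_k(\eta).
\]
Then $\nu=\lambda_x|_K$ and $\e\sum_I\ell_j\to\int_x^\infty\int_K\ell_x\,d\mu_y\,dy$. The first bound follows from \eqref{F}. For $I=\{1,\dots,n\}$ the same formulas give $\e^2\log w_I=F-F^-+o_*(1)$. The terms $q=0$ and $q=n$ in \eqref{wedge} then give the second bound.
\endproof

The upper bound allows some of the eigenvalues to be replaced by a contour. Estimates of Hankel operators by such multiple integrals are familiar in rational approximation; compare \cite{Par}.

\begin{lemma}[Upper bound]\label{upper}
Let $\Sigma\subset\HH$ be a compact set independent of $\e$. Suppose that $H$ is represented by a measure
\[
\mathfrak m=\sum_{j\in I_0}c_j\delta_{\eta_j}+\omega\,d\zeta
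\]
supported in $\Sigma$, whose second part lives on a contour of bounded length, on which $\e\log|\omega|\le2G\lambda_x+o(1)$. Then for real $\chi\in C_c^\infty(\HH\setminus\Sigma)$ with $\|\nabla\chi\|_2\le1$,
\[
\e^2\log\tau\le2F(x)-4\pi\Big(\int\chi\,d\lambda_x\Big)^2+o(1).
\]
In particular (with no contour and $\chi=0$), we always have $\e^2\log\tau\le2F+o(1)$.
\end{lemma}

\proof
Expand $\mathfrak m^{\otimes q}$ in \eqref{wedge} and take absolute values. Terms with a repeated atom vanish. The number of choices of atoms, the length of the contour and the factors $(2\Re\zeta_i)^{-1}$ together contribute $e^{O(1/\e)}$. By \eqref{cauchy} and \eqref{cj},
\[
\frac{\e^2}2\log\tau\le2\e\sum_j\max(\ell_j,0)+\sup\Big(2\e\sum_iG\lambda_x(\zeta_i)-\e^2\sum_{i\ne l}G(\zeta_i,\zeta_l)\Big)+o(1),
\]
where the supremum is over all configurations of at most $n$ points of $\Sigma$. The first term is at most $2\int_x^\infty\int\ell_x\,d\mu_y\,dy+o(1)$.

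For the supremum, take any sequence of configurations with $\e\to0$, and of points $x$ in a compact set. Pass to a subsequence on which $x$ converges and $\e\sum\delta_{\zeta_i}\to\nu$. Replacing $G$ by $\min(G,M)$ and then letting $M\to\infty$, we get $\liminf\e^2\sum_{i\ne l}G(\zeta_i,\zeta_l)\ge\|\nu\|^2$. So the upper limit of the bracket is $-\infty$ if $\nu$ has infinite energy, and is at most $\|\lambda_x\|^2-\|\lambda_x-\nu\|^2$ otherwise. Since $\int\chi\,d\nu=0$, the lemma follows from \eqref{dual} and \eqref{F}.
\endproof

\section{Construction of the data (I): Removing the cancellation}\label{first}

\proof[Proof of Theorem~\ref{two}(i)]
Let $\tilde b_j=z_jb_j$, where the $z_j$ are independent and uniformly distributed in $[1,1+\delta]$, with $\delta=e^{-1/\sqrt\e}=O(\e^\infty)$. For complex $\alpha,\alpha'$,
\begin{equation}\label{negmoment}
\mathbb E|\alpha+\alpha'z_j|^{-1/2}\le C\delta^{-1/2}\max(|\alpha|,|\alpha'|)^{-1/2}.
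\end{equation}
This is clear if $|\alpha'|\le|\alpha|/4$. Otherwise it follows from $\mathbb E|z_j-z|^{-1/2}\le C\delta^{-1/2}$, valid for all $z\in\mathbb C$.

Let $w(x)=\max_Iw_I$, computed with all $z_j=1$, and let $I$ attain the maximum. Pair $\wedge^{|I|}H$ with the unit vector in the direction of $e_I\otimes e_I$. The result is a polynomial in the $z_j$, affine in each of them, of modulus at most $\tau^{1/2}$. Its coefficient of $\prod_{j\in I}z_j$ has modulus $w(x)$. Applying \eqref{negmoment} once in each variable, we obtain
\[
\mathbb E\big(w/\tau^{1/2}\big)^{1/2}\le(C\delta^{-1/2})^n=\exp O(\e^{-3/2})\qquad\text{for all }(t,x).
\]

Integrate this over $|x|\le p$ and sum over $t\in\e^2\mathbb Z\cap[-p,p]$. There is a choice of the $z_j$ for which the total is at most $\exp O(\e^{-3/2})$. For this choice, Jensen's inequality gives
\[
\e^2\int_{-p}^p\log^+\big(w/\tau^{1/2}\big)\,dx=O(\e^{1/2})
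\]
at each of these times. By Lemmas~\ref{lower} and \ref{upper} and by \eqref{density}, at the same times
\begin{equation}\label{frozen}
\int\varphi\,(|u|^2-A^2)\,dx=o_*(1)\qquad\text{for each }\varphi\in C_c^\infty .
\end{equation}

Conservation of mass and energy and the Gagliardo-Nirenberg inequality give $\|\e u_x\|_2^2\lesssim1+\e^{-1}\|\e u_x\|_2$. Hence
\[
\Big|\partial_t\int\varphi|u|^2dx\Big|\le\|\varphi'\|_\infty\|u\|_2\|\e u_x\|_2\lesssim\e^{-1},
\]
and \eqref{frozen} holds uniformly for $|t|\le p$.

It remains to let $p$ depend on $\e$. Fix real functions $\varphi_1,\varphi_2,\ldots\in C_c^\infty$ that are dense in $C_0(\R)$. Choose $\e_p\downarrow0$ so that, for $\e<\e_p$, the datum $\tilde A$ lies in $\mathcal X$ and is within $\e^{p-1}$ of $A$ in the first $p$ seminorms. We also require that, for $\varphi_1,\dots,\varphi_p$, the largest error in \eqref{frozen} over $|t|\le p$ exceeds its upper limit by at most $1/p$. For $\e_{p+1}\le\e<\e_p$ let $A^\e$ be this datum. Then $A^\e=A+O(\e^\infty)$, and convergence holds against each $\varphi_m$. Since the mass is bounded, it holds against every test function.
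\endproof

\section{Construction of the data (II): Producing the cancellation}\label{second}

\proof[Proof of Theorem~\ref{two}(ii)]
By (B) there is an integer $k$ with
\[
k\pi\rho_0<4t_0\eta_0<(k+1)\pi\rho_0 .
\]
Let $\Delta>0$ be the smaller of the two differences.

\smallskip\noindent\underline{\it Step 1: choice of the point $x$.}
Let $\lambda_x'$ denote the density of $\lambda_x$. If $x$ is interior to the well $\{|A|\ge\eta_0\}$, then $\lambda_x'(\eta)$ is positive and jointly continuous near $(x,\eta_0)$. Moreover $\lambda_x'(\eta_0)\to0$ as $x$ tends to the right end of the well. Fix an interior point $\bar x$ with
\[
0<2\pi\lambda_{\bar x}'(\eta_0)<\Delta/4 .
\]

\smallskip\noindent\underline{\it Step 2: the estimate off the axis.}
Take $\beta$ from Proposition~\ref{interp}, with this $k$ and $\delta=\Delta/8$, and put
\[
\omega(\zeta)=\frac{\beta(\zeta)e^{-2\theta(\zeta)/\e}}{2\pi i\,B(\zeta)} .
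\]
For a measure $\nu$ on $(0,\infty)$,
\[
\partial_\xi G\nu(\eta+i\xi)=\int\Big(\frac{\xi}{(\eta+y)^2+\xi^2}-\frac{\xi}{(\eta-y)^2+\xi^2}\Big)d\nu(y).
\]
The second kernel is a multiple of the Poisson kernel. So for $V_x=G\mu-2G\lambda_x$,
\[
\frac{V_x(\eta+i\xi)-V_x(\eta)}{|\xi|}\to-\pi\rho_0+2\pi\lambda'_{\bar x}(\eta_0)\qquad\text{as }(x,\zeta)\to(\bar x,\eta_0).
\]
If $x$ lies in the well at level $\eta$, then \eqref{identity} reads $f(\eta)-2x\eta+V_x(\eta)=0$. Also $-2\Re\theta=-2x\eta+4t\eta\xi$, and $-\e\log|B|\le G\mu+o(1)$ by \eqref{blaschke}.

Combine these facts with Proposition~\ref{interp}(ii). We find compact neighborhoods $T$ of $t_0$ and $X$ of $\bar x$, and a number $r>0$, all independent of $p$, such that
\begin{align*}
\e\log|\omega(\zeta)|-2G\lambda_x(\zeta)
&\le-\pi\rho_0\min\big(k\xi,(k+1)\xi\big)-\pi\rho_0|\xi|\\
&\quad+4t_0\eta_0\xi+\tfrac34\Delta|\xi|+o(1)
\end{align*}
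for $t\in T$, $x\in X$ and all $\zeta\in\mathcal Q_r$ at distance $\gtrsim\e$ from the $\eta_j$. The first three terms on the right add up to
\[
\big(4t_0\eta_0-(k+1)\pi\rho_0\big)|\xi|\ \text{ if }\xi\ge0,\qquad\big(k\pi\rho_0-4t_0\eta_0\big)|\xi|\ \text{ if }\xi\le0 .
\]
Both expressions are at most $-\Delta|\xi|$. Hence
\begin{equation}\label{omega}
\e\log|\omega|\le2G\lambda_x+o(1).
\end{equation}
Shrinking $X$ and $r$, we may also assume that $\lambda_x'(\eta)$ is bounded below for $x\in X$ and $|\eta-\eta_0|<r$.

\smallskip\noindent\underline{\it Step 3: the contour.}
Let $\mathcal D$ be a rectangle with horizontal sides $\xi=\pm r/2$, whose vertical sides pass midway between consecutive $\eta_j$, within $O(\e)$ of $\eta_0\pm r/2$. Define
\[
\tilde b_j=\beta(\eta_j)\ \text{ if }\eta_j\in\mathcal D,\qquad\tilde b_j=b_j\ \text{ otherwise}.
\]
By Proposition~\ref{interp}(i), Lemma~\ref{gl} applies. For the resulting datum, the residue theorem gives the exact identity
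\[
\sum_{\eta_j\in\mathcal D}c_j\,e_{\eta_j}\otimes e_{\eta_j}=\oint_{\partial\mathcal D}e_\zeta\otimes e_\zeta\,\omega(\zeta)\,d\zeta .
\]
By \eqref{omega}, Lemma~\ref{upper} applies with $\Sigma=(K\cup\overline{\mathcal Q_r})\setminus\mathcal Q_{r/4}$ and a fixed $\chi\ge0$ supported in $\mathcal Q_{r/4}$, with $\chi(\eta_0)>0$. So there is $c>0$, independent of $p$, such that
\begin{equation}\label{gap}
\e^2\log\tau-2F\le-3c+o(1)\qquad\text{on }T\times X .
\end{equation}

\smallskip\noindent\underline{\it Step 4: the test function.}
Let $\chi_0\ge0$ be smooth, supported in $X$, with integral $1$. The function
\[
\chi_0(x)-\tfrac12\chi_0(x-L)-\tfrac12\chi_0(x+L)
\]
has zero integral and zero first moment, so it equals $\varphi''$ for some $\varphi\in C_c^\infty$. Fix $L$ so large that $F\le c/2$ on $X+L$ and $F^-\le c/2$ on $X-L$. On these two sets, Lemma~\ref{lower} gives $\e^2\log\tau-2F\ge-c+o_*(1)$. With \eqref{density} and \eqref{gap} we conclude that
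\[
\int\varphi\,(|u|^2-A^2)\,dx\le-2c+o_*(1),\qquad t\in T .
\]
Since $\varphi$, $T$ and $c$ do not depend on $p$, we finish by letting $p\to\infty$ slowly with $\e$, as in Section~\ref{first}.
\endproof

\section{Passage to generic data}\label{baire}

The functions with a unique, positive, nondegenerate global maximum form an open subset of $\mathcal S$, on which the maximum point $x_*$ depends continuously on $A$. Within it, $\mathcal B$ is defined by the countably many open conditions $(x-x_*)A'(x)<0$ for $1/N\le|x-x_*|\le N$. So $\mathcal B$ is a $G_\delta$ subset of a Fr\'echet space, and hence a Baire space, as claimed in the Introduction.

\begin{lemma}\label{open}
There is an open dense set $\mathcal O\subset\mathcal X$ such that, for every $A\in\mathcal O$ and $t_0\ne0$, conditions (A) and (B) hold for some $\eta_0$.
\end{lemma}

\proof
Let $\mathcal O$ consist of those $A$ for which (A) holds at all levels of some interval $[\eta',\eta'']$ with $\rho(\eta')/\eta'\ne\rho(\eta'')/\eta''$. This is an open condition, because simple turning points persist and the value of $\rho$ at a regular level depends continuously on $A$.

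To prove density, first perturb $A$ so that $|A|$ has a unique nondegenerate global maximum; in $\mathcal B$ this is already so. Then (A) holds on an interval $[\eta',\eta'']$ slightly below the maximum. If the two quotients are equal, increase $|A|$ slightly on a small interval where $\eta'<|A|<\eta''$. This decreases $\rho(\eta')$, leaves $\rho(\eta'')$ unchanged, and preserves $\mathcal B$.

For $A\in\mathcal O$ and $t_0\ne0$, the function $4t_0\eta/(\pi\rho(\eta))$ is continuous and nonconstant on $[\eta',\eta'']$. So it takes a non-integer value.
\endproof

\proof[Proof of Theorem~\ref{main}]
With $\varphi_m$ as in Section~\ref{first}, let
\[
D_m^\e(A,t)=\int\varphi_m\big(|u^\e[A](t,\cdot)|^2-A^2\big)\,dx .
\]
For fixed $\e$ this is continuous in $(A,t)$. Consider the following open subsets of $\mathcal X$.

Let $U_N$ be the set of $A$ for which there is $\e\in\mathcal E\cap(0,1/N)$ with $|D_m^\e(A,t)|<1/N$ for all $m\le N$ and $|t|\le N$. It is dense by Theorem~\ref{two}(i).

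For a compact interval $T$ with rational ends and a rational $c>0$, let $V_{m,T,c,N}$ be the set of $A$ for which there is $\e\in\mathcal E\cap(0,1/N)$ with $\max_TD_m^\e(A,\cdot)<-c$.

The boundary of an open set is closed and nowhere dense. Therefore
\[
\mathcal R=\Big(\mathcal O\cap\bigcap_NU_N\Big)\setminus\bigcup_{m,T,c,N}\partial V_{m,T,c,N}
\]
is a dense $G_\delta$ subset of $\mathcal X$.

Let $A\in\mathcal R$. Since $A$ lies in every $U_N$, there is a sequence $\e\to0$ in $\mathcal E$ along which each $D_m^\e(A,t)$ tends to $0$, locally uniformly in $t$.

Now let $t_0\ne0$. Apply Lemma~\ref{open} and Theorem~\ref{two}(ii), and approximate $\varphi$ uniformly by some $\varphi_m$. We obtain $m,T,c$, with $t_0$ interior to $T$, such that $A$ is in the closure of $V_{m,T,c,N}$ for every $N$. Since $A$ is on none of the boundaries, it belongs to all of these sets. So along a second sequence $\e\to0$ in $\mathcal E$ we have $D_m^\e(A,t)<-c$ for all $t\in T$.

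Comparing the two sequences at $t_0$ proves (i). For (ii), choose $t_0\ne0$ in the given interval. Test against $\varphi_m(x)$ times a nonzero, nonnegative bump in $t$ supported close to $t_0$, and compare the same two sequences.
\endproof

\begin{thebibliography}{99}

\bibitem{BT} M. Bertola and A. Tovbis, \emph{Universality for the focusing nonlinear Schr\"odinger equation at the gradient catastrophe point: rational breathers and poles of the tritronqu\'ee solution to Painlev\'e I}, Comm. Pure Appl. Math. 66 (2013), 678--752.

\bibitem{BK} J. C. Bronski and J. N. Kutz, \emph{Numerical simulation of the semi-classical limit of the focusing nonlinear Schr\"odinger equation}, Phys. Lett. A 254 (1999), 325--336.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{CT} H. D. Ceniceros and F.-R. Tian, \emph{A numerical study of the semi-classical limit of the focusing nonlinear Schr\"odinger equation}, Phys. Lett. A 306 (2002), 25--34.

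\bibitem{CM} S. R. Clarke and P. D. Miller, \emph{On the semi-classical limit for the focusing nonlinear Schr\"odinger equation: sensitivity to analytic properties of the initial data}, Proc. R. Soc. Lond. A 458 (2002), 135--156.

\bibitem{Con} T. Congy, G. A. El, G. Roberti, A. Tovbis, S. Randoux and P. Suret, \emph{Statistics of extreme events in integrable turbulence}, arXiv:2307.08884.

\bibitem{Dei} P. Deift, \emph{Some open problems in random matrix theory and the theory of integrable systems}, arXiv:0712.0849.

\bibitem{Do} Y. Do, \emph{A nonlinear stationary phase method for oscillatory Riemann-Hilbert problems}, Int. Math. Res. Not. (2011), 2650--2765.

\bibitem{EJLM} N. M. Ercolani, S. Jin, C. D. Lev\-er\-more and W. D. MacEvoy, \emph{The zero-dispersion limit for the odd flows in the focusing Zakharov-Shabat hierarchy}, Int. Math. Res. Not. (2003), 2529--2564.

\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, 1987.

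\bibitem{FHK} S. Fujii\'e, N. Hatzizisis and S. Kamvissis, \emph{Semiclassical WKB problem for the non-self-adjoint Dirac operator}, arXiv:2603.09204.

\bibitem{Gel} A. Gelash, D. Agafontsev, V. Zakharov, G. El, S. Randoux and P. Suret, \emph{Bound state soliton gas dynamics underlying the spontaneous modulational instability}, Phys. Rev. Lett. 123 (2019), 234102.

\bibitem{Ger} P. G\'erard, \emph{Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire}, S\'eminaire EDP, \'Ecole Polytechnique, 1992--1993.

\bibitem{Ing} A. E. Ingham, \emph{Some trigonometrical inequalities with applications to the theory of series}, Math. Z. 41 (1936), 367--379.

\bibitem{JM} R. Jenkins and K. D. T.-R. McLaughlin, \emph{The semiclassical limit of focusing NLS for a family of non-analytic initial data}, arXiv:1106.1699.

\bibitem{JLM} S. Jin, C. D. Levermore and D. W. McLaughlin, \emph{The semiclassical limit of the defocusing NLS hierarchy}, Comm. Pure Appl. Math. 52 (1999), 613--654.

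\bibitem{KMM} S. Kamvissis, K. D. T.-R. McLaughlin and P. D. Miller, \emph{Semiclassical Soliton Ensembles for the Focusing Nonlinear Schr\"odinger Equation}, Ann. of Math. Studies 154, Princeton, 2003; arXiv:nlin/0012034.

\bibitem{LL} P. D. Lax and C. D. Levermore, \emph{The small dispersion limit of the Korteweg-de Vries equation I--III}, Comm. Pure Appl. Math. 36 (1983).

\bibitem{MS} V. B. Matveev and M. A. Salle, \emph{Darboux Transformations and Solitons}, Springer, 1991.

\bibitem{Met} G. M\'etivier, \emph{Remarks on the well-posedness of the nonlinear Cauchy problem}, Contemp. Math. 368 (2005), 337--356.

\bibitem{Olv} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem{Par} O. G. Parf\"enov, \emph{Estimates of the singular numbers of the Carleson imbedding operator}, Math. USSR-Sb. 59 (1988), 497--514.

\bibitem{PT} J. P\"oschel and E. Trubowitz, \emph{Inverse Spectral Theory}, Academic Press, 1987.

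\bibitem{Tot} V. Totik, \emph{Weighted Approximation with Varying Weight}, Lecture Notes in Math. 1569, Springer, 1994.

\bibitem{TVZ} A. Tovbis, S. Venakides and X. Zhou, \emph{On semiclassical (zero dispersion limit) solutions of the focusing nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. 57 (2004), 877--985.

\bibitem{Var} G. G. Varzugin, \emph{Asymptotics of oscillatory Riemann-Hilbert problems}, J. Math. Phys. 37 (1996), 5869--5892.

\bibitem{ZS} V. E. Zakharov and A. B. Shabat, \emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Sov. Phys. JETP 34 (1972), 62--69.

\end{thebibliography}

\end{document}
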